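\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,framed,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cx}{\leq_{\rm cx}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Approximating convex bodies and all norms via random sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a log-concave random vector in $\R^d$ and let $1/d\le\eps\le 1/2$. We show that $N=\exp(c\eps^{-1}\log^6 d)$ independent copies of $X$ suffice to estimate $(\E\|X\|^p)^{1/p}$ up to a factor $1\pm\eps$, simultaneously for \emph{every} seminorm on $\R^d$ and every $1\le p\le\log d$. The same number of uniform points from an arbitrary convex body $K$ suffices to find a convex body $\hat K$ such that all but a fraction $1/d$ of each body lies in the $(1+\eps)$-dilate of the other. Both facts follow from an approximation of $X$ in the convex order.

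For fixed $\eps$ the sample size is quasi-polynomial in the dimension, whereas the convex hull of the sample and the empirical mean require exponentially many points. The exponent is optimal up to the power of the logarithm: for $C/d\le\eps\le c$, every procedure for either task needs $(\eps d)^{c/\eps}$ points.
\end{abstract}

\section{Introduction}

Let $X$ be a random vector in $\R^d$ with a log-concave density, for example a uniform point in a convex body. How much of its geometry is visible in a sample $X_1,\dots,X_N$ when $N$ is far smaller than exponential in $d$?

For one-dimensional marginals the answer is well understood. Gu\'edon and Rudelson \cite{GR} showed that the empirical mean approximates $\E|\inr{X,v}|^p$ in all directions when $p\ge2$ and $N\ge c(p,\eps)d^{p/2}\log d$. Mendelson reduced this to a linear number of points by discarding the largest observations in each direction.

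\begin{Theorem}[\cite{Men}]\label{thm:men}
Let $X$ be centred and log-concave, $p\ge2$, $0<\eps<1$ and $N\ge c_1(p)d\eps^{-2}\log(2/\eps)$. With probability at least $1-2\exp(-c_2(p)\eps^2N)$, for every $v\in\R^d$, a suitably trimmed mean of $(|\inr{X_i,v}|^p)_{i\le N}$ lies within a factor $1\pm\eps$ of $\E|\inr{X,v}|^p$.
\end{Theorem}

The result is stated in \cite{Men} for \emph{isotropic} vectors, that is, centred with identity covariance, but it is invariant under linear maps.

The $L_p$ balls recovered by Theorem \ref{thm:men} are of interest because of what they reveal about the measure or the body that generates them. Here we ask for the measure and the body themselves.

\begin{Question}\label{qu}
\begin{description}
\item[(a)] How many points are needed to estimate $\E\|X\|$ up to a factor $1\pm\eps$ for all seminorms at once, and not only for those of rank one?
\item[(b)] How many uniform points from a convex body $K$ are needed to recover $K$ up to a factor $1+\eps$?
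\end{description}
\end{Question}

Trimming does not help in (a). Let $X$ be standard gaussian, let $N\ge d$, and consider the norm whose unit ball is ${\rm conv}(\pm X_i)$. Its empirical mean and its trimmed means are at most $1$. Since $\|x\|\ge|x|^2/\max_i|\inr{x,X_i}|$, its true mean is typically at least $c\sqrt{d/\log N}$. So these estimators fail until $N$ is exponential in $d$, and estimating the density also has exponential cost (see \cite{KDR}). As far as we know, the best general answer available from a subexponential sample comes from estimating the covariance and applying the following comparison.

\begin{Theorem}[{\cite[Theorem 1.2]{Biz}}]\label{thm:gauge}
If $X$ is isotropic and log-concave and $G$ is a standard gaussian vector in $\R^d$, then every gauge (not necessarily symmetric) satisfies
$$
\frac{c}{\sqrt{\log d}}\,\E\|G\|\le\E\|X\|\le C\sqrt{\log d}\;\E\|G\|.
$$
\end{Theorem}

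The upper bound is due to Eldan and Lehec \cite{EL} and the lower bound to Bizeul and Klartag \cite{BK}, both combined with the third-moment estimate in \cite{Let}. Neither logarithm can be removed.

Part (b) goes back to Frieze, Jerrum and Kannan \cite{FJK}, and the known results for general bodies are mostly negative. The convex hull of the sample needs exponentially many points (see \cite{Nas} for what it achieves). No procedure can guarantee inclusions with fewer, because a cap of height $1/2$ can be cut from the unit ball at an exponentially small cost in volume. Goyal and Rademacher \cite{GoR} showed that $2^{c\sqrt d}$ points are needed to make the symmetric difference small, and Eldan \cite{El} showed that polynomially many points do not even determine the volume. Thus it is not enough to allow a small dilation, and it is not enough to allow a small exceptional set. We will see that allowing both changes the answer.

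\begin{Definition}
For $\lambda>0$ let $\D_\lambda X=\E X+\lambda(X-\E X)$, and let $\D_\lambda K$ be the dilate of $K$ by $\lambda$ about its barycentre. Let $\F$ be the set of convex $1$-Lipschitz functions on $\R^d$ that vanish at $0$, and put
$$
\rho_\lambda(X,X')=\sup_{f\in\F}\big(\E f(X)-\E f(\lambda X')\big).
$$
\end{Definition}

Throughout, $d\ge2$, $0<\eps,\eta\le1/2$ and
$$
\ell=\log\frac{d}{\eps\eta}.
$$
The geometric fact behind our results is that, up to a dilation, one fixed list of convex functions controls all the others.

\begin{Theorem}\label{thm:tests}
There is a set $\F_0\subset\F$ with $\log|\F_0|\le\exp(c\ell^6/\eps)$ such that any two isotropic log-concave vectors in $\R^d$ satisfy
$$
\rho_{1+\eps}(X,X')\le2\max_{f\in\F_0}|\E f(X)-\E f(X')|+\eta.
$$
\end{Theorem}

Call $V$ \emph{almost isotropic} if $|\E V|<\eta$ and $\|\Cov(V)^{1/2}-I\|_{HS}<\eta$. Let $\mathcal C$ be any family of log-concave laws that is known to contain the law of $X$. It may consist of all log-concave laws, or of all uniform measures on convex bodies.

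\begin{framed}
Use one part of the sample to find an affine map $\mathcal A$ for which $\mathcal AX$ is almost isotropic. On the rest, compute the empirical mean $\hat m(f)$ of $f(\mathcal AX)$ for each $f\in\F_0$. Return any $\hat X$ with law in $\mathcal C$ for which $\mathcal A\hat X$ is almost isotropic and
$$
|\E f(\mathcal A\hat X)-\hat m(f)|<\eta\quad\text{for every }f\in\F_0.
$$
\end{framed}

Expectations involving $\hat X$ are taken with the sample fixed. The conditions in the box are open, so the choice can be made measurably, from a countable subfamily of $\mathcal C$ that is dense in the quadratic Wasserstein metric. Our main result is the following.

\begin{Theorem}\label{thm:main}
There are absolute constants $c_0,c_1$ with the following property. Let $X$ have law in $\mathcal C$ and covariance $\Sigma$, and let
$$
N\ge\exp(c_0\ell^6/\eps).
$$
With probability at least $1-2\exp(-c_1\eta^2N/d)$, the procedure, run with $\eta/36$ in place of $\eta$, returns $\hat X$ with $\Cov(\hat X)\succeq\Sigma/4$ and
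\begin{equation}\label{eq:main}
\E f(X)\le\E f(\D_{1+\eps}\hat X)+\eta,\qquad \E f(\hat X)\le\E f(\D_{1+\eps}X)+\eta
\end{equation}
for every convex $f$ that is $1$-Lipschitz with respect to $|x|_\Sigma=|\Sigma^{-1/2}x|$.
\end{Theorem}

No symmetry, smoothness or knowledge of the position of $X$ is assumed. Both parts of Question \ref{qu} are special cases.

\begin{Corollary}\label{cor:norms}
Let $X$ be log-concave, $q\ge\log(d/\eps)$ and $N\ge\exp(cq^6/\eps)$. With probability at least $1-2e^{-\sqrt N}$, the sample yields a log-concave $\hat X$ such that for every seminorm on $\R^d$ and every $1\le p\le q$,
$$
(1-\eps)(\E\|X\|^p)^{1/p}\le(\E\|\hat X\|^p)^{1/p}\le(1+\eps)(\E\|X\|^p)^{1/p}.
$$
\end{Corollary}

\begin{Corollary}\label{cor:bodies}
Let $K\subset\R^d$ be a convex body and $N\ge\exp(c\ell^6/\eps)$. With probability at least $1-2e^{-\sqrt N}$, a sample of $N$ uniform points from $K$ yields a convex body $\hat K$ with
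$$
|K\setminus\D_{1+\eps}\hat K|\le\eta|K|\qquad\text{and}\qquad|\hat K\setminus\D_{1+\eps}K|\le\eta|\hat K|.
$$
\end{Corollary}

The dependence on $\eps$ is the correct one.

\begin{Theorem}\label{thm:lower}
There are absolute constants $c,C$ such that the following holds for $C/d\le\eps\le c$ and $N\le(\eps d)^{c/\eps}$. Let $X$ be uniform in an unknown origin-symmetric convex body $K$. No procedure that sees $N$ copies of $X$ performs either of these tasks with probability at least $1/2$ for every $K$:
\begin{description}
\item[(a)] estimating $\E\|X\|$ up to a factor $1\pm\eps$ for all norms at once;
\item[(b)] finding $\hat K$ as in Corollary \ref{cor:bodies} with $\eta=1/2$.
\end{description}
\end{Theorem}

Hence, in the whole range $C/d\le\eps\le c$, the optimal sample size for both problems satisfies
$$
\frac{\log(\eps d)}{\eps}\lesssim\log N\lesssim\frac{\log^6d}{\eps}.
$$

The closest positive results we know are those of Baliga \cite{Bal}. They concern densities whose logarithm has bounded Hessian and whose gaussian posteriors have uniformly bounded covariance, a class that contains no uniform measure on a convex body. For that class, learning the law in total variation costs $d^{\Theta(\sqrt d)}$ points. Learning the gradient of the log-density after adding gaussian noise of variance $s\in[1/d,1]$ costs $\exp(1/s)$ points, up to logarithmic factors in the exponent.

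This points to the main obstacle. Adding noise of variance $s$ to a uniform point of the cube changes its $\ell_\infty$ norm by about $\sqrt s$. Smoothing $X$ directly therefore requires $s\lesssim\eps^2$, and leads to the exponent $\eps^{-2}$.

Our proof has two components. In Section \ref{sec:sandwich} we represent $X$ as a gradient image of another log-concave vector $Z$, and show that smoothing $Z$ with variance $s$ costs only $s$, rather than $\sqrt s$, in the convex order. In Section \ref{sec:poly} we show that every smoothed log-concave vector is very close to a polynomial image of a gaussian, of degree $1/s$ up to logarithms. The two are combined in Section \ref{sec:proof}, and Theorem \ref{thm:lower} is proved in Section \ref{sec:lower}.

\vskip0.3cm
We write $c,C,c_0,\dots$ for positive absolute constants, which need not be the same at each occurrence, and $a\lesssim b$ for $a\le Cb$. The symbol $|\cdot|$ denotes the Euclidean norm, volume or cardinality. The vector $G$ is standard gaussian and, unless a coupling is specified, independent of everything else. We write $W_1$ for the $L_1$ Wasserstein distance, and $V\cx V'$ if $\E f(V)\le\E f(V')$ for all $f\in\F$.

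We use standard facts on log-concave measures freely; see \cite{BGVV}. Among them are Pr\'ekopa's theorem, the Brascamp--Lieb variance inequality, and the following consequence of Borell's lemma: every seminorm of a log-concave vector satisfies $(\E\|X\|^{p'})^{1/p'}\lesssim(p'/p)(\E\|X\|^p)^{1/p}$ for $1\le p\le p'$.

\section{A sandwich in the convex order}\label{sec:sandwich}

For a log-concave vector $Z$ and $r>0$, let $Y_r=Z+\sqrt rG$. Its density is $e^{-U_r}$, where $U_r$ is smooth and convex. Put $S_r=\nabla U_r(Y_r)$. Differentiating the gaussian kernel gives
\begin{equation}\label{eq:tweedie}
\E(Z\,|\,Y_r=y)=y-r\nabla U_r(y).
\end{equation}

\begin{Theorem}\label{thm:sandwich}
Let $Z$ have density $e^{-U}$, where $U$ is smooth and $0\preceq\nabla^2U\preceq I$. For $s>0$ set $M_s=Y_s-(1+s)S_s$. Then
$$
M_s\ \cx\ Z-\nabla U(Z)\ \cx\ M_s+sS_s,\qquad\text{and}\qquad S_s\cx G.
$$
\end{Theorem}

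Both ends of the sandwich are determined by the law of the smoothed vector $Y_s$, and they differ by a term of order $s$. The next lemma shows that every isotropic log-concave vector can be placed in the middle, up to an arbitrarily small error.

\begin{Lemma}\label{lem:lift}
Let $X$ be isotropic and log-concave. For every $0<\eta\le1/2$ there is a centred vector $Z$ as in Theorem \ref{thm:sandwich} with $\Cov(Z)\preceq6I$ and $W_1(X,Z-\nabla U(Z))\le\eta$.
\end{Lemma}

The vector $Z$ is an entropic version of one step of the Jordan--Kinderlehrer--Otto scheme \cite{JKO}. The alternating use of Pr\'ekopa's theorem and H\"older's inequality is borrowed from the proof of Caffarelli's contraction theorem by Fathi, Gozlan and Prod'homme \cite{FGP}.

\begin{proof}
Condition $X$ on a large ball and recentre. This gives a centred log-concave $X_0$ with compact convex support $\Omega$, with $\Cov(X_0)\preceq2I$ and $W_1(X,X_0)\le\eta/2$. Let $\mu$ be its law and let $\tau=\eta^2/(4d)$. For a continuous convex function $\chi$ on $\Omega$, define
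\begin{align*}
U^\chi(y)&=-\tau\log\int\exp\Big(-\frac{|x-y|^2}{2\tau}-\frac{\chi(x)}\tau\Big)\,d\mu(x),\\
(\Theta\chi)(x)&=\tau\log\int\exp\Big(-\frac{|x-y|^2}{2\tau}+\frac{1-\tau}\tau U^\chi(y)\Big)\,dy.
\end{align*}
By Pr\'ekopa's theorem $U^\chi$ is convex. Since $\Omega$ is bounded, $U^\chi(y)=|y|^2/2+O(1+|y|)$, so $\Theta\chi$ is finite on $\R^d$. After the substitution $y=x+w$, the second integrand is log-convex in $x$ for each $w$. By H\"older's inequality $\Theta\chi$ is convex on $\R^d$, and hence continuous.

With the supremum norm on $\Omega$, we have $\|\Theta\chi-\Theta\chi'\|_\infty\le(1-\tau)\|\chi-\chi'\|_\infty$. The continuous convex functions form a closed subset of $C(\Omega)$, so $\Theta$ has a fixed point $\chi$ among them. Put $U=U^\chi$ and consider the measure
$$
\exp\Big(-\frac{|x-y|^2}{2\tau}-\frac{\chi(x)}\tau+\frac{1-\tau}\tau U(y)\Big)\,d\mu(x)\,dy.
$$
Its first marginal is $\mu$, because $\Theta\chi=\chi$. Its second marginal is $e^{-U(y)}dy$, by the definition of $U$. So it is the law of a pair $(X_0,Z)$ in which $Z$ has density $e^{-U}$. Differentiating the formula for $U$,
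$$
\nabla U(y)=y-\E(X_0\,|\,Z=y),\qquad\nabla^2U(y)=I-\tau^{-1}\Cov(X_0\,|\,Z=y).
$$
Thus $\nabla^2U\preceq I$, while the convexity of $U$ gives $\Cov(X_0|Z)\preceq\tau I$. Therefore
$$
\E|X_0-(Z-\nabla U(Z))|^2\le\tau d=\eta^2/4.
$$
Finally, integration by parts shows that $\nabla U(Z)$ is centred with covariance $\E\nabla^2U(Z)\preceq I$. Since $Z=\E(X_0|Z)+\nabla U(Z)$, it follows that $Z$ is centred and $\Cov(Z)\preceq(1+\sqrt2)^2I\preceq6I$.
\end{proof}

The upper half of the sandwich rests on the inequality $W^2\preceq W$ for a symmetric matrix $0\preceq W\preceq I$. A related use of gradient contractions appears in the work of Harg\'e \cite{Har}.

\begin{proof}[Proof of Theorem \ref{thm:sandwich}]
Differentiate the convolution that defines $e^{-U_r}$, now placing the derivatives on $e^{-U}$. This gives
\begin{equation}\label{eq:score}
S_r=\E(\nabla U(Z)|Y_r),\qquad\nabla^2U_r(Y_r)=\E(\nabla^2U(Z)|Y_r)-\Cov(\nabla U(Z)|Y_r).
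\end{equation}
In particular $0\preceq\nabla^2U_r\preceq I$. By \eqref{eq:tweedie} and \eqref{eq:score}, $M_s=\E(Z-\nabla U(Z)|Y_s)$, and the first comparison is Jensen's inequality.

For the other two, by mollification it is enough to consider smooth convex $f$ with bounded first and second derivatives. We use the identity
\begin{equation}\label{eq:ibp}
\E\inr{h(Y_r),S_r}=\E\operatorname{div}h(Y_r),
\end{equation}
valid for bounded $C^1$ vector fields $h$ with bounded derivative. Locally uniformly in $r>0$, the density $e^{-U_r}$ decays exponentially and the second and third derivatives of $U_r$ are bounded (for the latter, see \eqref{eq:tweedie} and Lemma \ref{lem:cumulant} below). This justifies the differentiations and integrations by parts that follow.

Let $T_r(y)=y-\nabla U_r(y)$. Write $W=\nabla T_r=I-\nabla^2U_r$, $g=(\nabla f)\circ T_r$ and $H=(\nabla^2f)\circ T_r$, all evaluated at $Y_r$ inside expectations. The heat equation reads $\partial_rU_r=\frac12(\Delta U_r-|\nabla U_r|^2)$, and so
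$$
\partial_rT_r=\tfrac12\Delta T_r+(I-W)\nabla U_r.
$$
Set $a=\E\inr{g,\Delta T_r}$ and $b=\E\tr(HW^2)$. By the chain rule and \eqref{eq:ibp},
$$
\E\inr{g,WS_r}=\E\Delta(f\circ T_r)=a+b,\qquad\E\inr{g,S_r}=\E\tr(HW).
$$
Consequently
\begin{align*}
\frac d{dr}\E f(T_r(Y_r))&=\E\inr{g,\partial_rT_r}+\tfrac12\E\Delta(f\circ T_r)\\
&=\frac a2+\E\tr(HW)-(a+b)+\frac{a+b}2=\E\tr\big(H(W-\tfrac12W^2)\big)\ge0,
\end{align*}
since $H\succeq0$ and $0\preceq W\preceq I$. A conditional expectation is a best approximation in $L_2$, so
$$
\E|S_r-\nabla U(Z)|^2\le\E|\nabla U(Y_r)-\nabla U(Z)|^2\le rd.
$$
Hence $T_r(Y_r)\to Z-\nabla U(Z)$ in $L_2$ as $r\to0$. As $T_s(Y_s)=M_s+sS_s$, the second comparison follows.

For the last one, let $V_t=\sqrt t\,S_s+\sqrt{1-t}\,G'$, where $G'$ is an independent standard gaussian. By \eqref{eq:ibp} and gaussian integration by parts,
$$
\frac d{dt}\E f(V_t)=\tfrac12\E\tr\big(\nabla^2f(V_t)(\nabla^2U_s(Y_s)-I)\big)\le0.\qedhere
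$$
\end{proof}

\section{Polynomial approximation of smoothed measures}\label{sec:poly}

We keep the notation $Y_r,U_r,S_r$. In this section $Z$ is any isotropic log-concave vector.

\begin{Theorem}\label{thm:poly}
There are absolute constants $c_0,c_1$ such that the following holds. Let $0<s\le1$ and let $m\ge c_0\log(d/s)$ be an integer. Then there is a polynomial map $P:\R^d\to\R^{2d}$ of degree at most $c_1m^4/s$ with
$$
W_1\big((Y_s,S_s),P(G)\big)\le e^{-m/4}\qquad\text{and}\qquad\E|P(G)|^2\le6d/s.
$$
\end{Theorem}

The polynomial is a truncated Hermite expansion of a map built from the heat-flow transport of Kim and E.~Milman \cite{KM}. Controlling the first derivative of such transports through conditional covariances is a known method; see, e.g., \cite{MS}. We need derivatives of order $m$. The probabilistic input is the following estimate of Klartag and Lehec, stated there for the covariance process of stochastic localization at time $1/r$.

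\begin{Theorem}[{\cite[Theorem 61]{KL}}]\label{thm:KL}
There is an absolute constant $C_*\ge1$ such that for $r\ge C_*\log^2d$,
$$
\PP\big(\|\Cov(Z|Y_r)\|_{op}\ge2\big)\le\exp(-r/C_*).
$$
\end{Theorem}

For a smooth map $\Phi:\R^d\to\R^d$ and $j\ge1$, put
$$
[\Phi]_j(x)=\frac1{j!}\sup_{|u|=1}\big\|\nabla^j\inr{u,\Phi}(x)\big\|_{HS}.
$$
This is the norm of the $j$-th Taylor coefficient of $\Phi$, viewed as an operator from the Hilbert space $(\R^d)^{\otimes j}$ to $\R^d$. Operator norms multiply under tensor products, and symmetrization is a contraction. Composing Taylor expansions therefore gives
\begin{equation}\label{eq:chain}
[v\circ\Phi]_j(x)\le\sum_{i=1}^j[v]_i(\Phi(x))\sum_{\substack{j_1+\dots+j_i=j\\ j_1,\dots,j_i\ge1}}\ \prod_{l=1}^i[\Phi]_{j_l}(x),
\end{equation}
with no dependence on the dimension.

\begin{Lemma}\label{lem:cumulant}
Let $Z$ be log-concave, $r>0$ and $v(w)=r^{-1/2}\,\E(Z\,|\,Y_r=\sqrt r\,w)$. Then
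$$
\nabla v(w)=r^{-1}\Cov(Z\,|\,Y_r=\sqrt r\,w),\qquad\text{and}\qquad[v]_j(w)\le1\ \text{ for all }j\ge1,\ w\in\R^d.
$$
\end{Lemma}

The proof uses Appell polynomials, whose relation to Poincar\'e inequalities is also exploited in \cite{BaK}.

\begin{proof}
Let $\nu$ be the conditional law of $Z/\sqrt r$ given $Y_r=\sqrt r\,w$. Its density is $e^{-|z|^2/2}$ times a log-concave function, so its Poincar\'e constant is at most $1$. With $E_\theta(z)=e^{\inr{\theta,z}}/\int e^{\inr{\theta,\cdot}}d\nu$ we have $v(w+\theta)=\int zE_\theta(z)\,d\nu(z)$, which gives the formula for $\nabla v$.

For a symmetric tensor $A$ of order $j$, let $q_A(z)=\inr{A,\nabla_\theta^jE_\theta(z)|_{\theta=0}}$. Since $\int E_\theta\,d\nu=1$, the polynomial $q_A$ has mean zero for $j\ge1$. Since $\partial_{z_i}E_\theta=\theta_iE_\theta$, it satisfies $\partial_iq_A=jq_{A_i}$, where $A_i=A(e_i,\cdot)$. Now $\sum_i\|A_i\|_{HS}^2=\|A\|_{HS}^2$, so the Poincar\'e inequality and induction give $\|q_A\|_{L_2(\nu)}\le j!\|A\|_{HS}$. For a unit vector $u$,
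$$
\inr{A,\nabla^j\inr{u,v}(w)}=\Cov_\nu(\inr{u,\cdot},q_A)\le j!\|A\|_{HS}.\qedhere
$$
\end{proof}

\begin{Lemma}\label{lem:flow}
Let $(v_t)_{0\le t\le t_*}$ be a smooth family of vector fields with $[v_t]_j\le1$ for all $j\ge1$. Let $\Phi_t$ solve $\partial_t\Phi_t=\frac12v_t\circ\Phi_t$ with $\Phi_0={\rm id}$. For $x\in\R^d$ set
$$
\alpha_t(x)=[v_t]_1(\Phi_t(x)),\quad J_t(x)=\exp\Big(\frac12\int_0^t\alpha_u(x)\,du\Big),\quad\Gamma(x)=J_{t_*}(x)+\int_0^{t_*}J_t(x)\,dt.
$$
Then for every $m\ge1$, both $[\Phi_{t_*}]_m(x)$ and $[v_{t_*}\circ\Phi_{t_*}]_m(x)$ are at most $(6\Gamma(x))^m$.
\end{Lemma}

\begin{proof}
Fix $x$, put $z=1/(6\Gamma)$, and let $\beta(t)=\sum_{j=1}^m[\Phi_t]_jz^j$. Then $\beta(0)=z\le1/6$. Whenever $\beta(t)\le1/2$, \eqref{eq:chain} gives
\begin{equation}\label{eq:major}
\sum_{j=1}^m[v_t\circ\Phi_t]_jz^j\le\alpha_t\beta(t)+\sum_{i\ge2}\beta(t)^i\le\alpha_t\beta(t)+2\beta(t)^2.
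\end{equation}
Consider the largest initial interval on which $\beta(t)\le1/2$ and $\int_0^t\beta\le1$. On it, the integral form of the flow equation yields
$$
\beta(t)\le z+\int_0^t\big(\tfrac12\alpha_u+\beta(u)\big)\beta(u)\,du,
$$
so $\beta(t)\le ezJ_t$ by Gr\"onwall's inequality. By the choice of $z$, both $\beta(t)$ and $\int_0^t\beta$ are then at most $e/6<1/2$. By continuity, the interval is all of $[0,t_*]$. Thus $\beta(t_*)\le1/2$, and the left side of \eqref{eq:major} is at most $1$ at $t_*$. The terms with $j=m$ give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $R=e^m$, $r(t)=Re^{-t}$ and $t_*=\log(R/s)$. Let $v_t$ be the field of Lemma \ref{lem:cumulant} for $r=r(t)$, and let $\Phi_t$ be the flow of Lemma \ref{lem:flow}.

\emph{Step 1: the transport.} For $p_r=e^{-U_r}$, the heat equation is the continuity equation
$$
\partial_rp_r+\operatorname{div}\big(\tfrac12p_r\nabla U_r\big)=0.
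$$
The field $\frac12\nabla U_r$ is smooth and Lipschitz, uniformly for $r\in[s,R]$, so its flow carries $p_R$ to $p_r$. By \eqref{eq:tweedie}, in the variables $w=y/\sqrt r$ and $t$ this flow is $\Phi_t$. Hence, with $\xi=Y_R/\sqrt R$,
\begin{equation}\label{eq:marginal}
\Phi_t(\xi)\ \text{ has the law of }\ Y_{r(t)}/\sqrt{r(t)}.
\end{equation}
In particular, $(Y_s,S_s)$ has the law of $F(\xi)$, where
$$
F=\big(\sqrt s\,\Phi_{t_*},\ s^{-1/2}(\Phi_{t_*}-v_{t_*}\circ\Phi_{t_*})\big).
$$
Since $S_s=s^{-1/2}\E(G|Y_s)$, we have $\E|F(\xi)|^2\le2d+d/s\le3d/s$.

\emph{Step 2: a gaussian starting point.} By Jensen's inequality, the density of $\xi$ with respect to the standard gaussian measure satisfies
$$
\E_Z\exp\Big(\frac{\inr{x,Z}}{\sqrt R}-\frac{|Z|^2}{2R}\Big)\ge e^{-d/(2R)}\ge\frac12.
$$
Therefore $\PP(G\in\cdot)\le2\PP(\xi\in\cdot)$, and there is a coupling with $\PP(G\ne\xi)\le d/(2R)$. It follows that $\E|F(G)|^2\le6d/s$ and, by the Cauchy--Schwarz inequality,
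\begin{equation}\label{eq:start}
W_1(F(\xi),F(G))\le\frac{3d}{\sqrt{sR}}\le\frac12e^{-m/4}.
\end{equation}

\emph{Step 3: moments of $\Gamma$.} Since $\alpha_t\le1$, we always have $\Gamma\le3\sqrt{R/s}$, and hence $\Gamma^{2m}\le e^{3m^2}$.

Let $r_0=5C_*m^2$ and $t_0=\log(R/r_0)$. If $c_0$ is large, then $C_*\log^2d\le r_0\le R$ and $0\le t_0\le m\le t_*$. Consider the set of times
$$
\mathcal B(x)=\{t\in[0,t_0]:\alpha_t(x)>2/r(t)\}.
$$
By \eqref{eq:marginal}, Lemma \ref{lem:cumulant} and Theorem \ref{thm:KL}, each $t$ belongs to $\mathcal B(\xi)$ with probability at most $e^{-5m^2}$. By Step 2 and Markov's inequality,
$$
\PP(|\mathcal B(G)|>1)\le2me^{-5m^2}\le e^{-3m^2}.
$$
If $|\mathcal B(x)|\le1$, then $\int_0^{t_0}\alpha_t\,dt\le1+2/r_0\le2$. In that case $J_t\le e$ for $t\le t_0$, and $J_t\le e^{1+(t-t_0)/2}$ for $t\ge t_0$. Thus $\Gamma(x)\le em+3e\sqrt{r_0/s}$. Combining the two cases,
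\begin{equation}\label{eq:Gamma}
\E\,\Gamma(G)^{2m}\le(Cm^2/s)^m.
\end{equation}

\emph{Step 4: truncation.} By Lemma \ref{lem:flow}, every derivative of $F$ of positive order is bounded, and each of the $2d$ coordinates of $F$ satisfies $\|\nabla^mF_i\|_{HS}\le2s^{-1/2}m!(6\Gamma)^m$. If $h=\sum_nh_n$ is the Hermite expansion of such a function, then
$$
\E\|\nabla^mh(G)\|_{HS}^2=\sum_nn(n-1)\cdots(n-m+1)\,\E h_n(G)^2.
$$
Let $P$ be the part of degree at most $k$ of the Hermite expansion of $F$, where $k\ge2m$. Then $\E|P(G)|^2\le6d/s$, and by \eqref{eq:Gamma},
$$
\E|F(G)-P(G)|^2\le\Big(\frac2k\Big)^m\sum_i\E\|\nabla^mF_i(G)\|_{HS}^2\le\frac{8d}s\Big(\frac{Cm^4}{ks}\Big)^m.
$$
For $k=\lfloor c_1m^4/s\rfloor$ with $c_1$ large, this is at most $(8d/s)e^{-m}\le\frac14e^{-m/2}$. Together with \eqref{eq:start}, this completes the proof.
\end{proof}

\section{Entropy estimates and test functions}\label{sec:proof}

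The gap in the sandwich is dominated by a small gaussian vector, which we absorb into a dilation. The next lemma is a special case of a result of Brazitikos \cite[Corollary 1.3]{Bra}. We include a short derivation from Theorem \ref{thm:gauge}.

\begin{Lemma}\label{lem:absorb}
Let $X$ be isotropic and log-concave and let $\Lambda=C\sqrt{\log(d/\eta)}$, with $C$ large. Then $\E f(G/\Lambda)\le\E f(X)+\eta$ for every $f\in\F$.
\end{Lemma}

\begin{proof}
After subtracting a linear function, we may assume that $f\ge f(0)=0$ and that $f$ is $2$-Lipschitz. Let $a=\E f(X)+\eta/2$ and let $\|\cdot\|$ be the gauge of $\{f\le a\}$. By convexity $\|x\|\le1+f(x)/a$, so $\E\|X\|\le2$.

The gauge is a supremum of linear functionals $\inr{v,\cdot}$, and each of them satisfies $c|v|\le\E\inr{v,X}_+\le2$. Hence the gauge is Lipschitz with an absolute constant. Theorem \ref{thm:gauge}, applied to $\|\cdot\|+\delta|\cdot|$ with $\delta\to0$, gives $\E\|G\|\lesssim\sqrt{\log d}$. By gaussian concentration, $\PP(\|G\|>\Lambda)\le\eta^2/(16d)$. Therefore
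$$
\E f(G/\Lambda)\le a+2\,\E|G|\mathbf 1_{\{\|G\|>\Lambda\}}\le a+\eta/2.\qedhere
$$
\end{proof}

\begin{Theorem}\label{thm:entropy}
The isotropic log-concave laws on $\R^d$ can be partitioned into $n$ classes, with $\log n\le\exp(c\ell^6/\eps)$, so that $\rho_{1+\eps}(X,X')\le\eta$ whenever $X$ and $X'$ are in the same class.
\end{Theorem}

For comparison, the logarithm of the covering number of the Banach--Mazur compactum at a fixed scale is exponential in $d$ \cite{Pis}.

\begin{proof}
Let $\Lambda$ be as in Lemma \ref{lem:absorb} and let $s=\eps/\Lambda$. Given $X$, take $Z$ from Lemma \ref{lem:lift}, and let $M=M_s$ and $S=S_s$ be as in Theorem \ref{thm:sandwich}.

The vector $Z$ need not be isotropic, so we first change coordinates. We have $sI\preceq\Cov(Y_s)\preceq7I$. Put $\tilde s=s/7$ and $Q=(\Cov(Y_s)/(1+\tilde s))^{1/2}$, so that $\tilde sQ^2\preceq sI$. Let $G''$ be an independent centred gaussian with covariance $sI-\tilde sQ^2$. Then $\tilde Z=Q^{-1}(Z+G'')$ is isotropic and log-concave, and $Y_s$ has the law of $Q\tilde Y$, where $\tilde Y=\tilde Z+\sqrt{\tilde s}\,G$. If $\tilde S$ is the gradient of the potential of $\tilde Y$, evaluated at $\tilde Y$, then $M$ has the law of
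$$
Q\tilde Y-(1+s)Q^{-1}\tilde S.
$$
This is the image of $(\tilde Y,\tilde S)$ under a linear map of norm at most $C/\sqrt s$. Applying Theorem \ref{thm:poly} with $m=\lceil C\ell\rceil$, we obtain a polynomial map $P:\R^d\to\R^d$ with
$$
W_1(M,P(G))\le\eta,\qquad\E|P(G)|^2\le e^{C\ell},\qquad\deg P\le k=\lceil C\ell^{9/2}/\eps\rceil.
$$

The polynomial maps of degree at most $k$ form a space of dimension at most $d(d+1)^k$. By the volumetric estimate, the relevant ball of the gaussian $L_2$ norm has an $\eta$-net of cardinality $n$, where
$$
\log n\le C\ell\,d(d+1)^k\le\exp(C'\ell^6/\eps).
$$
Classify $X$ by a point of the net nearest to $P$.

Let $X,X'$ be in the same class, so that $W_1(M,M')\le4\eta$. Let $\lambda=1+\eps$ and $f\in\F$. By Lemma \ref{lem:lift}, the upper half of the sandwich and convexity,
$$
\E f(X)\le\E f(M+sS)+\eta\le\frac1\lambda\E f(\lambda M)+\frac\eps\lambda\E f(\lambda S/\Lambda)+\eta.
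$$
By the lower half of the sandwich and Lemma \ref{lem:lift}, both applied to $X'$,
$$
\E f(\lambda M)\le\E f(\lambda M')+4\lambda\eta\le\E f(\lambda X')+5\lambda\eta.
$$
By $S\cx G$ and Lemma \ref{lem:absorb},
$$
\E f(\lambda S/\Lambda)\le\E f(\lambda G/\Lambda)\le\E f(\lambda X')+\lambda\eta.
$$
Thus $\rho_\lambda(X,X')\le7\eta$, and it remains to replace $\eta$ by $\eta/7$.
\end{proof}

To pass from a partition to test functions we choose one witness for each pair of classes, as in Yatracos' minimum distance method \cite{Yat}.

\begin{proof}[Proof of Theorem \ref{thm:tests}]
Let $\lambda=(1+\eps)^{1/4}$ and $\eta'=\eta/7$. Apply Theorem \ref{thm:entropy} with parameters $\lambda-1$ and $\eta'$, and choose representatives $V_1,\dots,V_n$ of the classes. For each ordered pair $(i,j)$, choose $f_{ij}\in\F$ that attains
$$
\Delta_{ij}=\sup_{f\in\F}\big(\E f(V_i/\lambda)-\E f(\lambda V_j)\big)=\lambda^{-1}\rho_{\lambda^2}(V_i,V_j)
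$$
up to $\eta'$. Let $\F_0=\{f_{ij}\}$.

Suppose that $X$ is in class $i$, that $X'$ is in class $j$, and that $\delta=\max_{\F_0}|\E f(X)-\E f(X')|$. Then
$$
\E f_{ij}(V_i/\lambda)\le\E f_{ij}(X)+\eta'\le\E f_{ij}(X')+\delta+\eta'\le\E f_{ij}(\lambda V_j)+\delta+2\eta',
$$
so $\Delta_{ij}\le\delta+3\eta'$. The class $\F$ is invariant under $f\mapsto t^{-1}f(t\,\cdot)$ for $t>0$, and therefore
$$
\rho_{\lambda^4}(X,X')\le\rho_\lambda(X,V_i)+\lambda\rho_{\lambda^2}(V_i,V_j)+\lambda^3\rho_\lambda(V_j,X')\le\eta'+\lambda^2(\delta+3\eta')+\lambda^3\eta'.
$$
Since $\lambda^4\le3/2$, this is at most $2\delta+\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that the procedure with parameter $\eta\le1/72$ achieves \eqref{eq:main} with error $36\eta$. Split the sample into three parts of nearly equal size.

On the first part, apply Theorem \ref{thm:men} with $p=2$ and accuracy $c\eta/\sqrt d$ to the normalized differences of pairs of points. These are centred and log-concave with covariance $\Sigma$. Choose a positive definite $\hat\Sigma$ whose quadratic form agrees with the resulting estimate, in every direction, up to twice that accuracy. For small $c$, all eigenvalues of $\hat\Sigma^{-1/2}\Sigma\hat\Sigma^{-1/2}$ then differ from $1$ by less than $\eta/\sqrt d$.

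Let $\hat b$ be the empirical mean of the second part, and set $\mathcal Ax=\hat\Sigma^{-1/2}(x-\hat b)$. By Bernstein's inequality in each coordinate, $V=\mathcal AX$ is almost isotropic with conditional probability at least $1-2d\exp(-c\eta^2N/d)$.

For $f\in\F$ we have $|f(V)|\le|V|$, so $f(V)$ has $\psi_1$ norm at most $C\sqrt d$. By Bernstein's inequality on the third part, with conditional probability at least $1-2|\F_0|\exp(-c\eta^2N/d)$,
$$
|\hat m(f)-\E f(V)|<\eta\quad\text{for all }f\in\F_0.
$$
If $c_0$ is large, the three events hold together with the required probability. On their intersection $X$ itself is an admissible output, so the procedure returns some $\hat X$.

Let $\hat V=\mathcal A\hat X$. Put $V^\circ=\Cov(V)^{-1/2}(V-\E V)$, and define $\hat V^\circ$ in the same way. Almost isotropy gives
$$
\E|V-V^\circ|\le2\eta,\qquad\E|\D_{1+\eps}V-(1+\eps)V^\circ|\le3\eta,
$$
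and likewise for $\hat V$. Hence $|\E f(V^\circ)-\E f(\hat V^\circ)|\le6\eta$ on $\F_0$. By Theorem \ref{thm:tests}, both $\rho_{1+\eps}(V^\circ,\hat V^\circ)$ and $\rho_{1+\eps}(\hat V^\circ,V^\circ)$ are at most $13\eta$. So every convex $1$-Lipschitz $f$ satisfies
$$
\E f(V)\le\E f(\D_{1+\eps}\hat V)+18\eta,\qquad\E f(\hat V)\le\E f(\D_{1+\eps}V)+18\eta.
$$
Since $\D_{1+\eps}$ commutes with affine maps and $|x|_\Sigma\le2|\hat\Sigma^{-1/2}x|$, this is \eqref{eq:main} with error $36\eta$. Finally, $\Cov(\hat V)\succeq(1-\eta)^2I\succeq\Cov(V)/4$.
\end{proof}

In both corollaries the stated probability follows from Theorem \ref{thm:main}, because $c_1\eta^2N/d\ge\sqrt N$ for the parameters chosen below.

\begin{proof}[Proof of Corollary \ref{cor:norms}]
Let $C_0\ge1$ be an absolute constant such that $\E\|V\|^{2p}\le C_0^{2p}(\E\|V\|^p)^2$ for every log-concave $V$, every seminorm and every $p\ge1$. Apply Theorem \ref{thm:main} with $\eta=\eps^2/(qC_0^{2q+1})$, so that $\ell\lesssim q$.

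Fix a nonzero seminorm and $1\le p\le q$. Let $a=(\E\|X\|^p)^{1/p}$ and $\hat a=(\E\|\hat X\|^p)^{1/p}$, and normalize so that $\max(a,\hat a)=1$. If $|\inr{v,\cdot}|\le\|\cdot\|$, then $\inr{\Sigma v,v}\le\E\|X\|^2\le C_0^2$. Hence $\|x\|\le C_0|x|_\Sigma$.

Define $t_0$ by $t_0^p=C_0^{2p}/\eps$. Let $\varphi(t)=t^p$ on $[0,t_0]$, and continue $\varphi$ along its tangent for $t>t_0$. The function $f=\varphi(\|\cdot\|)$ is convex, with Lipschitz constant at most $pC_0t_0^{p-1}\le\eps/\eta$ with respect to $|\cdot|_\Sigma$. Moreover $0\le t^p-\varphi(t)\le t^{2p}/t_0^p$. If $a=1$, then \eqref{eq:main} gives
$$
1-\eps\le\E f(X)\le\E\|\D_{1+\eps}\hat X\|^p+\eps\le\big((1+2\eps)\hat a\big)^p+\eps,
$$
where we used $\|\E\hat X\|\le\hat a$. Thus $\hat a\ge1-4\eps$. If $\hat a=1$, the same argument gives $a\ge1-4\eps$. Now replace $\eps$ by $\eps/8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bodies}]
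Let $\mathcal C$ consist of the uniform measures on convex bodies, and apply Theorem \ref{thm:main} with parameters $\eps/2$ and $\eps\eta/4$. Let $\hat K$ be the support of $\hat X$.

An isotropic convex body, in our normalization, contains the Euclidean unit ball \cite[Theorem 4.1]{KLS}. So each of $K$ and $\hat K$ contains a $|\cdot|_\Sigma$-ball of radius $1/2$ about its barycentre. Let $f$ be the $|\cdot|_\Sigma$-distance from $\D_{1+\eps/2}\hat K$. By \eqref{eq:main}, $\E f(X)\le\eps\eta/4$, while $f\ge\eps/4$ outside $\D_{1+\eps}\hat K$. Markov's inequality gives the first claim. The second follows by exchanging the two bodies.
\end{proof}

\section{The lower bound}\label{sec:lower}

We cut random caps from the Euclidean unit ball $B_2^d$, in the spirit of \cite{El}. The caps are too small to be located from the sample, but they are so numerous that even a point at depth $17\eps$ is likely to be removed.

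Let $\kappa=\eps d$. Under the assumptions of Theorem \ref{thm:lower}, we may take $\kappa$ larger and $\eps$ smaller than any given absolute constants. Set
$$
a^2=\frac{\log\kappa}{68\,\eps},\qquad H_x=\{g\in\R^d:|\inr{g,x}|>a\},
$$
so that $28\log\kappa\le a^2\le d/68$. Let $\nu$ be the multiple of the standard gaussian measure for which $\nu(H_x)=\kappa$ when $|x|=1$. Let $\Pi$ be a Poisson process with intensity $\nu$, and put
$$
K=\{x\in B_2^d:\Pi\cap H_x=\emptyset\}.
$$
Since $\Pi$ is finite, $K$ is a symmetric convex body. We assume that $N\le e^{a^2/14}=\kappa^{c/\eps}$.

Call two nonzero vectors \emph{separated} if the cosine of their angle lies in $[-1/2,1/2]$. The fraction of directions that are not separated from a given one is at most $2e^{-d/8}$. If $x,y\in B_2^d$ are separated, with directions $u,u'$, then every $g\in H_x\cap H_y$ satisfies $|\inr{g,u\pm u'}|>2a$ for one choice of sign, and $|u\pm u'|^2\le3$. The gaussian tail at $t\ge1$ is of order $e^{-t^2/2}/t$, and so
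\begin{equation}\label{eq:overlap}
\nu(H_x\cap H_y)\le C\kappa ae^{-a^2/6}\le\kappa e^{-a^2/7}\le\frac1{\kappa N}.
\end{equation}
The same tail estimate shows that
\begin{equation}\label{eq:depth}
\nu(H_x)\ge c\kappa e^{-34\eps a^2}=c\sqrt\kappa\qquad\text{if }|x|\ge e^{-17\eps}.
\end{equation}

\begin{Lemma}\label{lem:lower}
Let $K$ be as above and, given $K$, let $X_1,\dots,X_N$ be independent and uniform in $K$.
\begin{description}
\item[(1)] With probability at least $0.99$, $|K|\ge e^{-2\kappa}|B_2^d|$.
\item[(2)] Let $L$ be a random convex body that is conditionally independent of $K$ given the sample, and let $\xi$ be a fresh uniform point of $L$. Then
$$
\PP\big(|L|\ge e^{-4\kappa}|B_2^d|\ \text{ and }\ \xi\in e^{12\eps}K\big)\le0.01.
$$
\end{description}
\end{Lemma}

\begin{proof}
Let $\sigma$ be the normalized surface measure of $K\cap S^{d-1}$. By convexity, $|K|\ge\sigma|B_2^d|$. We have $\E\sigma=e^{-\kappa}$, and two unit vectors $u,u'$ both lie in $K$ with probability $\exp(-2\kappa+\nu(H_u\cap H_{u'}))$. By \eqref{eq:overlap},
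$$
\E\sigma^2\le e^{-2\kappa}\big(e^{1/\kappa}+2e^{\kappa-d/8}\big).
$$
Part (1) follows from Chebyshev's inequality.

For (2), let $H=\bigcup_{i\le N}H_{X_i}$. Given the sample, the law of $\Pi$ is that of a Poisson process with intensity $\nu$ on the complement of $H$, reweighted by $|K|^{-N}$. Fix $x\in B_2^d$. Split the unweighted process into its independent parts $\Pi_1$, on $H_x\setminus H$, and $\Pi_2$, on the rest. Adding points can only shrink the body, so
$$
\E\,|K(\Pi_1\cup\Pi_2)|^{-N}\mathbf 1_{\{\Pi_1=\emptyset\}}=\PP(\Pi_1=\emptyset)\,\E|K(\Pi_2)|^{-N}\le\PP(\Pi_1=\emptyset)\,\E|K(\Pi_1\cup\Pi_2)|^{-N}.
$$
The last expectation is finite for almost every sample. Therefore
\begin{equation}\label{eq:posterior}
\PP(x\in K\,|\,X_1,\dots,X_N)\le\exp(-\nu(H_x\setminus H)).
\end{equation}

Let $\mathcal E$ be the set of $x\in B_2^d$ that satisfy $|x|<e^{-17\eps}$ or are not separated from some $X_i$. Since $N\le e^{d/16}$ and $17\kappa\le d/16$,
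$$
|\mathcal E|\le\big(e^{-17\kappa}+2Ne^{-d/8}\big)|B_2^d|\le3e^{-17\kappa}|B_2^d|.
$$
By \eqref{eq:overlap}, \eqref{eq:depth} and \eqref{eq:posterior}, every $x\notin\mathcal E$ lies in $K$ with conditional probability at most $\exp(1-c\sqrt\kappa)$.

If $|L|\ge e^{-4\kappa}|B_2^d|$, then $e^{-12\eps}\xi$ is uniform in a set of volume at least $e^{-16\kappa}|B_2^d|$, and it falls in $\mathcal E$ with probability at most $3e^{-\kappa}$. By conditional independence, the probability in (2) is at most $3e^{-\kappa}+\exp(1-c\sqrt\kappa)\le0.01$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Run the procedure on the random body $K$.

Suppose that it performs task (b). With probability at least $0.49$, it succeeds and the event in Lemma \ref{lem:lower}(1) holds. In that case
$$
|\hat K|\ge\tfrac12(1+\eps)^{-d}|K|\ge e^{-4\kappa}|B_2^d|,
$$
and at least half of $\hat K$ lies in $(1+\eps)K$. This contradicts Lemma \ref{lem:lower}(2) for $L=\hat K$.

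Suppose that it performs task (a). Draw $L$ from the conditional law of $K$ given the sample, conditionally independently of $K$ and of the procedure. By Jensen's inequality, with probability at least $1/4$ the output is correct for both $K$ and $L$. So with probability at least $0.24$ it is correct for both and $|L|\ge e^{-2\kappa}|B_2^d|$. Fix such $K$ and $L$, and let $\xi$ be uniform in $L$. Testing the output on the norm $\|\cdot\|_K$ gives
$$
\E\|\xi\|_K\le\frac{1+\eps}{1-\eps}\le1+3\eps.
$$
Comparing $L$ with the centred ball of equal volume gives $\E|\xi|\ge\frac d{d+1}e^{-2\eps}\ge1-3\eps$. The variable $\|\xi\|_K-|\xi|$ is nonnegative and has mean at most $6\eps$, and $|\xi|\le1$. By Markov's inequality, $\xi\in(1+12\eps)K$ with probability at least $1/2$. This again contradicts Lemma \ref{lem:lower}(2).
\end{proof}

\section{Concluding Remarks}

Our bounds determine $\log N$ up to a power of $\log d$, and we have not tried to minimize that power. For fixed $\eps$ a real gap remains: the lower bound is $d^{c/\eps}$ and the upper bound is quasi-polynomial. We do not know whether $d^{C(\eps)}$ points suffice. Theorem \ref{thm:lower} does show that no sample size of the form $c(\eps)d^{C}$ is enough, so the linear bound of Theorem \ref{thm:men} cannot extend from linear functionals to general norms.

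The procedure is a statistical one, and we make no claim about its running time. The set $\F_0$ is not explicit, and the vector $Z$ of Lemma \ref{lem:lift} is used only to count and is never estimated. It would be interesting to find an explicit family of test functions for Theorem \ref{thm:tests}, and an algorithm whose running time is comparable to the sample size.

\end{document}
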